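\documentclass{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.3in]{geometry}
\newtheorem{theorem}{Theorem}
\newtheorem*{nonumtheorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{example}{Example}
\numberwithin{equation}{section}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\bN}{\mathbf{N}}
\newcommand{\bP}{\mathbf{P}}
\newcommand{\bQ}{\mathbf{Q}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Prim}{Prim}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\pr}{pr}
\DeclareMathOperator*{\colim}{colim}

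\begin{document}
\title{On the parity of birational permutations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Over a finite field of characteristic two with at least four elements, can a Cremona transformation permute the rational points oddly? For the plane the answer is known to be no. We prove that it is no in all dimensions up to five, and for every smooth projective variety of such a dimension whose structure sheaf has no higher cohomology. In higher dimension we prove the same whenever the graph of the map has a resolution. The tool is a Hochschild cycle on the space of pairs of points.
\end{abstract}
\maketitle

Let $X$ be a smooth projective variety over $k=\mathbf{F}_q$. A birational self-map $f$ of $X$ is a \emph{birational permutation} if $f$ and $f^{-1}$ are defined at all rational points. It then permutes the finite set $X(k)$. Cantat \cite{Can} showed that for odd $q$ every permutation of $\bP^n(k)$, $n\geq2$, arises in this way. For $q=2^m\geq4$ he left open whether odd permutations occur.

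For $n=2$ they do not. This is due to Asgarli, Lai, Nakahara and Zimmermann \cite{ALNZ} and to Genevois, Lonjou and Urech \cite{GLU}, who treat all smooth rational surfaces. Both proofs go through generators of the plane Cremona group, and no comparable generators are known in higher dimension. So we look for a different reason.\medskip

\textbf{Aim:} Find an invariant of the orderings of $X(k)$ which detects parity, and which every birational permutation has to preserve.\medskip

There is a natural candidate. Suppose $u$ is a function on pairs of distinct points with $u(x,x')+u(x',x)=1$. In characteristic two the sum
\begin{equation}\label{eq:berl}
\sum_{x<x'}u(x,x')
\end{equation}
changes by $1$ when the ordering $<$ is changed by a transposition. On the affine line, $u=x/(x+x')$ leads to Berlekamp's discriminant \cite{Ber}. In general $u$ exists only locally, has a pole along the diagonal, and is not preserved by $f$. We shall remove the dependence on $u$ by a trace formula.

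\subsection{The results}
Throughout, $q=2^m\geq4$. Call a smooth projective variety $X/k$ \emph{acyclic} if $H^0(X,\cO_X)=k$ and $H^i(X,\cO_X)=0$ for $i>0$. Examples are $\bP^n$, smooth hypersurfaces of degree at most $N$ in $\bP^N$, and, by \cite{CR}, all smooth projective rational varieties.

\begin{nonumtheorem}[Parity]
Let $X$ be acyclic of dimension at most $5$. Then every birational permutation of $X$ induces an even permutation of $X(k)$. In particular this holds for $\bP^n$ with $n\leq5$.
\end{nonumtheorem}

Resolution of singularities is used only in dimension at most three, where it is a theorem of Cossart and Piltant \cite{CP}. In dimensions four and five we do not resolve the map. The theorem is a case of the following one. A \emph{modification} is a proper birational morphism of varieties, and the \emph{graph} $\Gamma\subseteq X\times X$ of $f$ is the closure of its graph on the domain of definition.

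\begin{nonumtheorem}[Criterion in any dimension]
Let $f$ be a birational permutation of an acyclic variety $X$. Suppose that, outside a closed subset of dimension at most $1$, the graph of $f$ is covered by open sets which admit a modification with smooth source. Then $f$ induces an even permutation of $X(k)$.
\end{nonumtheorem}

See Theorem \ref{thm:main} and Corollary \ref{cor:five}. The criterion applies to all automorphisms, in every dimension. For arbitrary birational permutations in dimension at least six we do not have an unconditional proof. There the criterion reduces the question to resolution of singularities in characteristic two. Proofs of resolution have recently been announced \cite{Hu,Tia}, and \cite{PS} reports one in Lean. Granting any of them, the Parity Theorem holds in all dimensions. We do not use them.

The invariant of orderings is constructed in \S\ref{sec:traces} and \S\ref{sec:pairs}. The substitute for resolution is a finiteness theorem, proved in \S\ref{sec:mod}. The two are combined in \S\ref{sec:proof}.

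\section{Traces of Frobenius}\label{sec:traces}

\subsection{The complex}
Write $F$ for the $q$-power Frobenius. It is the identity on underlying spaces, so $F_*$ only changes module structures. We drop signs, as the characteristic is two.

Let $T$ be a smooth quasi-projective $k$-scheme. Let $\cC(T)$ be the dg category of bounded below complexes of flasque $\cO_T$-modules with bounded coherent cohomology. We bound cardinalities to make it small. Let $\cC^{ac}(T)$ be the full subcategory of acyclic complexes.

For either category, let $C(-)$ be the Hochschild complex with coefficients in the bimodule $\operatorname{Hom}(-,F_*-)$. It is spanned by chains $[\Theta|\gamma_1|\cdots|\gamma_r]$, where the $\gamma_i$ are composable morphisms leading from some $M$ to some $M'$, and $\Theta\colon M'\to F_*M$. The cohomological degree of this chain is the sum of the degrees, minus $r$. We only need to write down chains with $r\leq1$. For these the differential is
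\begin{equation}\label{eq:diff}
\partial[\Theta]=[d\Theta],\qquad
\partial[\Theta|\gamma]=[d\Theta|\gamma]+[\Theta|d\gamma]+[\Theta\gamma]+[\gamma\Theta].
\end{equation}
Define
\[
\cH(T):=C(\cC(T))/C(\cC^{ac}(T)).
\]
This complex is strictly functorial for restriction to open sets and for proper direct images.

We use the localization theorem: a dg quotient by a subcategory stable under the endofunctor gives an exact triangle of such Hochschild complexes. See \cite[\S3]{HSS}, and \cite{Kel} for the untwisted case. It identifies $\cH(T)$ with the Hochschild complex of perfect complexes on $T$, twisted by $F_*$. The next statement is a form of the fixed point formula for coherent sheaves, cf.\ \cite{Ful}.

\begin{proposition}\label{prop:trace}
\begin{enumerate}
\item $H^i\cH(T)=0$ for $i\neq0$, and $H^0\cH(T)$ is the space $k^{T(k)}$ of functions on $T(k)$. This is compatible with restriction to open sets.
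\item If $\Theta\colon M\to F_*M$ is closed of degree $0$, the value of $[\Theta]$ at $y$ is the trace of $\Theta$ on the derived fibre of $M$ at $y$.
\item Proper direct image acts on $H^0$ by summation over the fibres.
\end{enumerate}
\end{proposition}

\begin{proof}
For $T=\Spec R$, Morita invariance gives the groups $\operatorname{Tor}^{R\otimes R}_*(R,F_*R)$. The diagonal and the graph of $F$ meet transversally, in $T(k)$. This gives (1) for affine $T$. The general case follows from the Mayer--Vietoris sequence supplied by the localization theorem. Claim (2) is naturality for pullback to $y$.

By the Koszul resolution, the identity map $k(y)\to F_*k(y)$ has trace $1$ at $y$, since Frobenius is zero on $\mathfrak m_y/\mathfrak m_y^2$. So these classes form the standard basis of $k^{T(k)}$. For them (3) is clear.
\end{proof}

\subsection{Data and their primitives}

\begin{definition}
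A \emph{datum} $\bN$ on $T$ consists of objects $N^1,N^2\in\cC(T)$ and closed morphisms
\[
\iota,t\colon N^2\to N^1\ \text{ of degrees }0,1,\qquad
\alpha,\beta\colon N^1\to F_*N^2\ \text{ of degrees }1,2,
\]
such that $\alpha t=\beta\iota$ and $t\alpha=\iota\beta$. Its \emph{cycle} is
\[
c(\bN):=[\alpha|t]+[\beta|\iota]\in\cH^1(T).
\]
A \emph{primitive} of $\bN$ is an element $b\in\cH^0(T)$ with $\partial b=c(\bN)$, taken modulo boundaries.
\end{definition}

By Eq.\ \ref{eq:diff}, $c(\bN)$ is indeed a cycle. By Proposition \ref{prop:trace}, the set $\Prim(\bN)$ of primitives is a torsor under $k^{T(k)}$. Two primitives \emph{agree at $y$} if their difference vanishes at $y$. To give a primitive on $T$, it suffices to give one near each rational point $y$, up to agreement at $y$. Primitives can be restricted and pushed forward.

If $N^1$ and $N^2$ are acyclic, then $c(\bN)=0$ in $\cH(T)$, and so $\Prim(\bN)=k^{T(k)}$.

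An \emph{equivalence} of data is a pair of quasi-isomorphisms commuting with $\iota,t,\alpha,\beta$.

\begin{lemma}[Transport]\label{lem:transport}
An equivalence $\bN\to\bN'$ induces a bijection $\Prim(\bN)\cong\Prim(\bN')$, compatible with restriction and proper direct image. For acyclic data it is the identity of $k^{T(k)}$. Suppose primitives of $\bN$ and $\bN'$ are given by the same formula, in morphisms which commute with the equivalence. Then they correspond to each other.
\end{lemma}

\begin{proof}
Let $\mathcal W(T)$ be the dg category whose objects are the quasi-isomorphisms in $\cC(T)$, and whose morphisms are strictly commuting pairs. Form the complex $\cH$ for it as before. Modulo acyclic objects, $M\mapsto(\mathrm{id}_M)$ is a quasi-equivalence $\cC(T)\to\mathcal W(T)$. Indeed, it is left adjoint to the source functor, the unit is the identity, and the counit is a quasi-isomorphism. Hence the source and target functors induce the same isomorphism on $H^*\cH$.

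An equivalence of data is a datum in $\mathcal W(T)$. Its primitives therefore map bijectively to both $\Prim(\bN)$ and $\Prim(\bN')$. All claims follow from this description.
\end{proof}

We also need a standard formula from homological perturbation theory.

\begin{lemma}[Transfer]\label{lem:transfer}
Let $z$ be a cycle which is a sum of chains with $r\leq1$. Suppose each object $N$ in it comes with closed maps $i\colon M\to N$, $p\colon N\to M$ and a homotopy $h$, with $pi=1$ and $dh+hd=1+ip$. Then $z$ is homologous to the cycle obtained by the substitutions
\[
[\Theta]\mapsto[p\Theta i],\qquad
[\Theta|\gamma]\mapsto[p\Theta i|p\gamma i]+[p\Theta h\gamma i]+[p\gamma h\Theta i].
\]
\end{lemma}

\begin{proof}
The maps $(\gamma_1,\dots,\gamma_r)\mapsto p\gamma_1h\gamma_2h\cdots h\gamma_ri$ form an $A_\infty$-functor, compatible with $F_*$, from the category on the $N$'s and $M$'s to the category on the $M$'s. On the $M$'s we take the trivial retraction, so there it is the identity. The inclusion of the $M$'s is a quasi-equivalence, so the functor induces its inverse on Hochschild homology. The substitutions are its effect on chains.
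\end{proof}

\section{Pairs of points}\label{sec:pairs}

\subsection{The datum of an involution}
Let $Z$ be a quasi-projective variety with an involution $\sigma$, and put $\eps:=1+\sigma$. Let $\fa\subseteq\cO_Z$ be a nonzero ideal which contains $\eps\cO_Z$ and is generated by invariant functions, locally on $Z/\sigma$. Write $A^j$ for the direct image of $\fa^j$ on $Z/\sigma$. Then $\eps A^j\subseteq A^{j+1}$. For $j\geq1$ define a complex
\begin{equation}\label{eq:N}
N^j:=\bigoplus_{i\geq0}A^{j+i}\,t^i,\qquad \deg t=1,\qquad d=\eps t .
\end{equation}
There are inclusions $\iota\colon N^{j+1}\to N^j$, and multiplication by $t$ is a map $N^{j+1}\to N^j$ of degree $1$. Let $\varphi$ raise coefficients to the $q$-th power. Since $q\geq4$, it maps $N^1$ to $F_*N^4$. All these maps are closed and commute. Hence
\[
\alpha:=t\varphi,\qquad\beta:=t^2\varphi
\]
map $N^1$ to $F_*N^2$ and satisfy the relations of a datum.

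Given a proper map $\rho\colon Z/\sigma\to T$, apply the Godement resolution and then $\rho_*$. Call the result $\bN(Z/T)$. It is a datum on $T$, provided that $N^1,N^2$ have bounded coherent cohomology. The construction is contravariant for equivariant maps $Z'\to Z$ over $T$ which carry $\fa$ into $\fa'$. We also allow filtered colimits along such maps. The Godement resolution and $\rho_*$ will be left out of the notation.

\subsection{Explicit primitives}
A \emph{splitting} is a rational function $u$ on $Z$ with $\sigma u=u+1$ and $u\fa\subseteq\cO_Z$. Given one, put
\[
s:=u\sigma\colon N^{j+1}\to N^j,\qquad w:=\varphi s+s\varphi\colon N^2\to F_*N^4 .
\]
We have $\eps s+s\eps=1$. So $ds=t$, and $dw=\varphi t+t\varphi=0$. Define
\begin{equation}\label{eq:b}
b(u):=[t\varphi|s]+[st\varphi|\iota]+[sw]_{N^2}.
\end{equation}
A subscript names the object on which a chain with $r=0$ lives. The three terms have the boundaries
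\begin{gather*}
[t\varphi|t]+[t\varphi s]_{N^2}+[st\varphi]_{N^1},\\
[t^2\varphi|\iota]+[st\varphi]_{N^2}+[st\varphi]_{N^1},\qquad\text{and}\qquad[tw]_{N^2}.
\end{gather*}
Their sum is $c(\bN)$. So $b(u)$ is a primitive.

\begin{lemma}\label{lem:change}
Let $u$ and $u'=u+g$ be splittings, and let $M_j:=\ker(\eps|A^j)$. Then the cycle $b(u)+b(u')$ is homologous to
\[
[g\varphi]_{M_1}+[g(u'^q+u')\varphi]_{M_2}.
\]
\end{lemma}

\begin{proof}
We have $A^j=M_j\oplus uM_{j+1}$. Let $i\colon M_j\to N^j$ be the inclusion in degree $0$, and let $p$ be the projection given by this decomposition. Put $h=0$ in $t$-degree $0$, and
\[
h\big((n+un')t^{a+1}\big):=un\,t^a\qquad(n,n'\text{ invariant}).
\]
Then $dh+hd=1+ip$ and $ph=0$, and these maps commute with $\iota$. Apply the substitutions of Lemma \ref{lem:transfer} to $b(u')$. Write $s',w'$ for its operators, and let $n$ be invariant.

\textbf{(1)} In $[t\varphi|s']$ only $[ps'ht\varphi i]$ survives, because $p$ kills multiples of $t$ and $h$ kills $t$-degree $0$. We have $ht\varphi n=u\varphi n$ and
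\[
s'(u\varphi n)=(u+g)(u+1)\varphi n=(u^2+u+g)\varphi n+ug\varphi n .
\]
The result is $[(u^2+u+g)\varphi]_{M_1}$.

\textbf{(2)} In $[s't\varphi|\iota]$ nothing survives. The same two reasons remove two of the terms, and $p\iota h=0$ removes the third.

\textbf{(3)} We have $w'n=(u'^q+u')\varphi n$, which is invariant. So $[s'w']$ becomes $[g(u'^q+u')\varphi]_{M_2}$.

Adding the case $g=0$ gives the claim.
\end{proof}

Suppose $\sigma$ acts freely over a rational point $y$ of $Z/\sigma$. We call $y$ \emph{split} if its two geometric preimages are rational, and \emph{inert} if $F$ exchanges them.

\begin{corollary}\label{cor:inert}
Let $Z/\sigma\to T$ be a closed immersion, let $y$ be inert, and let $u,u'$ be splittings which are regular above $y$. Then $b(u)$ and $b(u')$ agree at $y$. This also holds for any datum obtained from a system of schemes mapping equivariantly to $Z$, with $u,u'$ pulled back from $Z$.
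\end{corollary}

\begin{proof}
Near $y$ we have $1=\eps u\in\fa$, so $M_1=M_2$. The difference is therefore $[g(1+u'^q+u')\varphi]_{M_1}$. The coefficient is an invariant function, so it extends to a function on $T$ near $y$. It vanishes at $y$, because $u'^q=u'+1$ at the two preimages. Apply Proposition \ref{prop:trace}(2).
\end{proof}

\subsection{The symmetric square}
Let $V$ be a geometrically integral quasi-projective variety. Take $Z=V^2$, with the swap $\sigma$ and the ideal $\fa=I$ of the diagonal $\Delta$. On $\Sym^2V$ put $\cN_1:=\eps A^0$ and $\cN_2:=\eps A^1$. Write $\cO_\Delta^2$ for the sheaf of squares in $\cO_\Delta$. There are exact sequences
\begin{equation}\label{eq:four}
\begin{aligned}
&0\to\cO_{\Sym^2V}\to A^0\to\cN_1\to0,&\quad&0\to\cN_1\to\cO_{\Sym^2V}\to\cO_\Delta^2\to0,\\
&0\to A^1\to A^0\to\cO_\Delta\to0,&&0\to\cN_1\to A^1\to\cN_2\to0 .
\end{aligned}
\end{equation}
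To see this, let $R$ be a reduced $k$-algebra with basis $(e_a)$. The invariants of $R\otimes R$ are spanned by $\eps(R\otimes R)$ and the $e_a\otimes e_a$. The products $e_a^2$ are linearly independent. This gives the second sequence, and shows that $\ker(\eps|A^1)=\cN_1$, which gives the fourth.

\begin{lemma}[Periodicity]\label{lem:period}
Attach to each sheaf $M$ in Eq.\ \ref{eq:four} objects $H^i(M)$ of an abelian category, zero for large $i$, with long exact sequences. If they vanish for $A^0$, $\cO_\Delta$ and $\cO_\Delta^2$, then they vanish for $\cN_1$ and $\cN_2$.
\end{lemma}

\begin{proof}
The first row gives $H^i(\cN_1)\cong H^{i+1}(\cO_{\Sym^2V})\cong H^{i+1}(\cN_1)$. So these objects are zero. Now use the second row.
\end{proof}

Note that $\cO^2_\Delta\cong\cO_\Delta$ as a sheaf of abelian groups, naturally in $V$.

\begin{lemma}\label{lem:exact}
Let $R$ be a smooth integral $k$-algebra, or a valuation ring over $k$ of a function field. Let $I$ be the kernel of $R\otimes R\to R$. Then $\ker(\eps|I^{j+1})=\eps I^j$ for all $j\geq0$.
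\end{lemma}

\begin{proof}
In both cases $\Omega:=\Omega^1_{R/k}$ is flat, and the inverse Cartier operator $\Omega^b_R\to H^b(\Omega_R^\bullet)$ is an isomorphism for all $b$. For valuation rings these are theorems of Gabber--Ramero \cite[\S6.5]{GR} and Gabber \cite[Appendix]{KST}; see \cite[\S2]{KM}.

\textbf{(1)} The surjection $\Sym^j\Omega\to I^j/I^{j+1}$ is bijective, since its source is torsion-free and it is bijective over the fraction field. So $\eps$ induces on $\Sym^\bullet\Omega$ the derivation $\delta$ with $\delta x=dx$ and $\delta(dx)=0$.

\textbf{(2)} We claim that $(\Sym^\bullet\Omega,\delta)$ has cohomology $R^2$, the subring of squares, in degree $0$, and none elsewhere. Filter by the powers of the ideal generated by the squares of $1$-forms. This filtration is finite in each degree. The $a$-th graded piece is
\[
\Sym^a_{R^2}(\{\omega^2:\omega\in\Omega\})\otimes_{R^2}\Omega_R^\bullet ,
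\]
with the de Rham differential on the second factor. The identification is clear for free modules, and extends to flat ones by colimits. By flatness and the Cartier isomorphism, the cohomology of these pieces is $\Sym^a\Omega\otimes_R\bigwedge^b\Omega$. The next differential is a derivation sending the class of $x\,dx$ to $(dx)^2$. So it is the Koszul differential, which is exact except for $a=b=0$.

\textbf{(3)} Let $z\in I^{j+1}$ be invariant. By Eq.\ \ref{eq:four}, $z=\eps y$ for some $y$. Suppose $y\in I^a$ with $a<j$. Then the class of $y$ in $I^a/I^{a+1}$ is $\delta$-closed. By (2) it is the class of an invariant element, namely some $\eps y'$ if $a>0$, and some $x\otimes x$ if $a=0$. Subtracting it moves $y$ into $I^{a+1}$. After finitely many steps $y\in I^j$.
\end{proof}

In particular, for smooth $V$ the complexes $N^1,N^2$ are resolutions of $\cN_1,\cN_2$.

\subsection{The invariant of an ordering}\label{ss:inv}
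Let $X$ be smooth, quasi-projective and geometrically integral. Let $B\to X^2$ be the blow-up of the diagonal, with exceptional divisor $E$. Put $\fa=\cO_B(-E)$ and $Y:=B/\sigma$.

The blow-up is covered by invariant affine charts on which $\fa$ is generated by $e=\eps z$, for some function $z$. Such a chart is obtained by adjoining invariant fractions, so $\eps\cO_B\subseteq(e)$ on it. For any function $x$, the function $x+(\eps x/e)z$ is invariant. Hence $\cO_B=\cO_Y\oplus\cO_Yz$. It follows that $Y$ is smooth, and that the $e$'s define a divisor $D\subset Y$ with preimage $E$. Moreover $u=z/e$ is a local splitting, and $N^j$ is a resolution of $M_j=\cO_Y(-jD)$. So $\bN(B/Y)$ is a datum.

The derived direct image of $\cO_B(-jE)$ on $X^2$ is $I^j$, for all $j\geq0$. Hence, for any proper map $\Sym^2X\to T$,
\begin{equation}\label{eq:blowup}
\bN(X^2/T)\longrightarrow\bN(B/T)\quad\text{is an equivalence.}
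\end{equation}

\begin{proposition}\label{prop:local}
Let $u$ and $u'=u+g$ be splittings near $y\in Y(k)$. The difference of $b(u)$ and $b(u')$ at $y$ is $g(y)$ if $y$ is split. It is $0$ if $y$ is inert or lies on $D$.
\end{proposition}

\begin{proof}
Use Lemma \ref{lem:change}. Off $D$ the difference is $g(y)(1+u'^q+u')(y)$. The function $u'^q+u'$ is $0$ at split points and $1$ at inert points.

On $D$, the map $\varphi$ multiplies the generator $e^j$ of $M_j$ by $e^{j(q-1)}$. So the difference is the value of
\[
g\,e^{q-1}+g(u'^q+u')\,e^{2q-2}.
\]
Here $g$ has a pole of order at most $1$ along $D$, and $u'^q+u'$ has one of order at most $q$. The two terms are thus divisible by $e^{q-2}$ and $e^{q-3}$. Both vanish at $y$, as $q\geq4$.
\end{proof}

Let $<$ be a total order on $X(k)$. Near a split point $\{x,x'\}$ with $x<x'$, choose a splitting with $u(x,x')=0$. Near the other rational points choose any splitting. By the proposition, the $b(u)$ define a primitive
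\[
b(<)\in\Prim(\bN(B/Y))
\]
which does not depend on these choices. It is compatible with isomorphisms and with passing to open subsets of $X$. Reversing the order of one pair replaces $u$ by $u+1$ at one split point.

Now let $X$ be acyclic. Apply Lemma \ref{lem:period} to the cohomology of the cone of $R\Gamma(\Sym^2\Spec k,M)\to R\Gamma(\Sym^2X,M)$. By the K\"unneth formula, it shows that $\cN_1$ and $\cN_2$ have no cohomology. By Eq.\ \ref{eq:blowup}, the direct image of $\bN(B/Y)$ on $\Spec k$ is acyclic. So the direct image of $b(<)$ is a number
\[
\lambda(<)\in k .
\]
This is our replacement for the sum in Eq.\ \ref{eq:berl}. Proposition \ref{prop:trace}(3) gives:

\begin{theorem}\label{thm:lambda}
Let $X$ be acyclic, and let $<$ and $<'$ be total orders on $X(k)$. Then $\lambda(<)+\lambda(<')$ is the number, modulo $2$, of pairs on which the two orders disagree.
\end{theorem}

\section{Modifications}\label{sec:mod}

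For a variety $V$, define
\[
\cR_V:=\colim_{g\colon V'\to V}Rg_*\cO_{V'},
\]
where $g$ runs through the modifications of $V$. Blow-ups are cofinal among these, and blow-ups of an open subset extend to $V$. So $\cR_V$ is compatible with restriction to open sets. It has bounded quasi-coherent cohomology, and $R\pi_*\cR_{V'}=\cR_V$ for every modification $\pi\colon V'\to V$.

\subsection{Smooth varieties}

\begin{theorem}\label{thm:vanish}
If $V$ is smooth, then $\cR_V=\cO_V$.
\end{theorem}

Given resolution of singularities, this follows from the theorem of Chatzistamatiou and R\"ulling \cite{CR}; compare \cite[\S9]{Hub}. We need it without resolution. The proof follows the pattern of the arguments of Quillen and Gabber for the Gersten conjecture \cite{CHK}. Elmanto and Morrow \cite{EM} used that pattern to avoid resolution for logarithmic forms.

\begin{lemma}\label{lem:curve}
Let $S$ be an affine variety and $h\in\cO(S)[z]$ a monic polynomial of positive degree. Let $V\to\mathbf A^1_S$ be a modification which is an isomorphism where $h\neq0$. Then every class $\xi\in H^i(V,\cO)$ with $i>0$ vanishes on some modification of $V$.
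\end{lemma}

\begin{proof}
\textbf{(1)} Extend $V$ to a modification $\overline V\to\bP^1_S$ which is an isomorphism outside $\{h=0\}$. For some $M\geq0$, the class $\xi$ comes from $H^i(\overline V,L)$, where $L=\cO(M\infty)$.

For a modification $V'\to V$ with function field $K$, let $C\subseteq V'\times_S\overline V$ be the closure of the generic fibre $\bP^1_K$. Write $\psi\colon C\to V'$ for the projection. By the flattening theorem \cite[5.2.2]{RG}, we can choose $V'$ so that $\psi$ is flat. After normalizing, $V'$ is normal as well. The map $C\to\bP^1_{V'}$ is an isomorphism outside $\{h(z)=0\}$. The diagonal is a section of $\psi$. Write $x$ for the coordinate of $\mathbf A^1_S$, viewed as a function on $V'$.

\textbf{(2)} Choose $N$ with $N\deg h>M$, and put
\[
g_1:=1+h(z)^N,\qquad g_2:=1+(z-x)h(z)^N .
\]
These are monic in $z$. Let $T_1,T_2\subset\bP^1_{V'}$ be their zero schemes. They are finite and free over $V'$. As $h(z)$ is invertible on them, they lie in $C$. Restriction to the diagonal and to the $T_\nu$ gives a map
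\[
\operatorname{res}\colon R\psi_*L\longrightarrow\mathcal E:=\cO_{V'}\oplus\cO_{T_1}\oplus\cO_{T_2}.
\]
Let $\ell:=(\mathrm{id},\Tr,-\Tr)\colon\mathcal E\to\cO_{V'}$. The monic polynomials $(z-x)g_1$ and $g_2$ have degree $N\deg h+1$, and their difference is $z-x-1$. So their roots have the same power sums up to exponent $M$. This says that
\begin{equation}\label{eq:newton}
\ell\ \text{ kills all polynomials in $z$ of degree at most $M$.}
\end{equation}

\textbf{(3)} We claim that $\ell\circ\operatorname{res}=0$ in the derived category. The fibres of $\psi$ are curves, so the cone $\mathcal Q$ of $\operatorname{res}$ lies in degrees $\leq0$. It suffices to factor $\ell$ through $\mathcal E\to H^0(\mathcal Q)$.

At the generic point, $H^0(\mathcal Q)$ is the quotient of $\mathcal E$ by the polynomials of degree at most $M$. So by Eq.\ \ref{eq:newton} there is a unique factorization there. As $V'$ is normal, it remains to show that it is regular at each point of codimension one.

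Let $R$ be the discrete valuation ring at such a point. The scheme $C_R$ is dominated by a scheme $\widetilde C$ obtained from the regular surface $\bP^1_R$ by successively blowing up closed points above $\{h=0\}$. The section and the $T_\nu$ lift to $\widetilde C$. Hence, over $R$, the map $\operatorname{res}$ factors through $R\Gamma(\widetilde C,L)=R[z]_{\leq M}$. By Eq.\ \ref{eq:newton}, $\ell\circ\operatorname{res}=0$ over $R$. This gives the factorization over $R$, and proves the claim.

\textbf{(4)} The map $T_\nu\to\overline V$ factors through the affine scheme $\Spec\cO(S)[x,z]/(g_\nu)$. So $\xi$ vanishes on $T_\nu$. Thus $\operatorname{res}(\xi)=(\xi|_{V'},0,0)$, and the claim gives $\xi|_{V'}=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:vanish}]
In degree $0$ this is the normality of $V$. For higher degrees we may pass to $\overline k$, since the blow-up of an ideal is dominated by the blow-up of the product of its Galois conjugates. Let $\pi$ be the blow-up of a nonzero ideal $J$, with zero set $Z$. We must kill $R^i\pi_*\cO$ near a given point.

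Gabber's presentation lemma \cite[Thm.\ 3.1.1]{CHK} says the following. After shrinking $V$ around the point, there is an \'etale map $\phi\colon V\to\mathbf A^1_S$, with $S$ affine and open in an affine space, which maps $Z$ isomorphically onto a closed subscheme $Z_0$ finite over $S$, and which satisfies $\phi^{-1}(Z_0)=Z$.

Then $\phi$ also identifies the infinitesimal neighbourhoods of $Z$ and $Z_0$. So $J=\phi^*J_0$ for an ideal $J_0$ with zero set $Z_0$. This set is contained in the zero set of a monic polynomial. By flat base change, $R^i\pi_*\cO$ is generated by classes from the blow-up of $J_0$. Kill these by Lemma \ref{lem:curve} and pull back along $\phi$.
\end{proof}

\subsection{The graph of a birational map}
The next argument is modelled on the one in Deligne's finiteness theorem \cite{Del}: global finiteness forces local finiteness when the doubtful set is finite.

\begin{lemma}\label{lem:deligne}
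Let $\pi\colon\Gamma\to X$ be a proper map of varieties, and let $\cR$ be a complex on $\Gamma$ with bounded quasi-coherent cohomology. Suppose $R\pi_*\cR$ has coherent cohomology. Suppose $\cR$ has coherent cohomology outside a closed set $\Sigma$ which is finite over $X$. Then $\cR$ has coherent cohomology.
\end{lemma}

\begin{proof}
Let $\mathcal G$ be a cohomology sheaf of $\cR$. Choose a coherent subsheaf $\mathcal G_0$ which equals $\mathcal G$ outside $\Sigma$. The quotient $\mathcal J$ is a union of coherent sheaves supported on $\Sigma$. So it has no higher direct images, and $R^p\pi_*\mathcal G$ is coherent for $p>0$. The hypercohomology spectral sequence now shows that $\pi_*\mathcal G$ is coherent too. Hence $\pi_*\mathcal J$ is coherent. The functor $\pi_*$ is exact and faithful on quasi-coherent sheaves supported on $\Sigma$. So every ascending chain of coherent subsheaves of $\mathcal J$ stabilizes, and $\mathcal J$ is coherent.
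\end{proof}

\begin{theorem}[Finiteness]\label{thm:finite}
Let $\Gamma$ be the graph of a birational self-map of a smooth projective variety $X$. Suppose that, outside a closed set $\Sigma$ of dimension at most $1$, it is covered by open sets which admit a modification with smooth source. Then $\cR_\Gamma$ has coherent cohomology.
\end{theorem}

\begin{proof}
If $g\colon U'\to U$ is a modification with $U'$ smooth, then $\cR_U=Rg_*\cO_{U'}$ by Theorem \ref{thm:vanish}. So $\cR_\Gamma$ has coherent cohomology outside $\Sigma$. By the same theorem, $R\pi_{i*}\cR_\Gamma=\cO_X$ for both projections $\pi_1,\pi_2$.

Since $\dim\Sigma\leq1$, there is a finite set $Z_i\subset X$ such that $\pi_i|_\Sigma$ is finite over $X\setminus Z_i$. By Lemma \ref{lem:deligne}, $\cR_\Gamma$ has coherent cohomology outside $\pi_i^{-1}(Z_i)$. This holds for $i=1$ and $i=2$. So it has coherent cohomology outside the finite set $\Gamma\cap(Z_1\times Z_2)$. Apply the lemma once more.
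\end{proof}

\section{The parity theorem}\label{sec:proof}

\begin{theorem}\label{thm:main}
Let $f$ be a birational permutation of an acyclic variety $X$, with graph $\Gamma$. If $\cR_\Gamma$ has coherent cohomology, then $f$ induces an even permutation of $X(k)$. This is the case under the hypothesis of Theorem \ref{thm:finite}.
\end{theorem}

\textit{Beware:} $f$ need not be defined at the points of degree two, and these give rational points of $\Sym^2X$. Corollary \ref{cor:inert} takes care of them.

\begin{proof}
There are open sets $W_1,W_2\subseteq X$, both containing $X(k)$, such that $f\colon W_1\to W_2$ is an isomorphism. We identify both with $W:=\pi_1^{-1}W_1=\pi_2^{-1}W_2\subseteq\Gamma$. Let $<_1$ be a total order on $X(k)$, and let $<_2$ be its image under $f$. They induce the same order $<$ on $W(k)$. By Theorem \ref{thm:lambda}, we have to show that $\lambda(<_1)=\lambda(<_2)$.

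Choose closed embeddings $\Sym^2X\subseteq\bP$ and $\Sym^2\Gamma\subseteq\bP_0$ into projective spaces. Embed $\Sym^2\Gamma$ in $\bQ:=\bP_0\times\bP\times\bP$, using $\Sym^2\pi_1$ and $\Sym^2\pi_2$ for the last two factors. Let $\pr_1,\pr_2\colon\bQ\to\bP$ be the projections to these factors. Put
\[
\bP_i:=\bP\setminus(\Sym^2X\setminus\Sym^2W_i),\qquad\bQ_i:=\pr_i^{-1}(\bP_i).
\]
Then $\bQ_i\cap\Sym^2\Gamma=\Sym^2W$ for both $i$.

\textbf{(1)} \emph{A datum on $\bQ$.} Define
\[
\bN^+:=\colim_{\Gamma'}\bN(\Gamma'^2/\bQ),
\]
where $\Gamma'$ runs through the projective modifications of $\Gamma$. For a sheaf $M$ defined functorially on each $\Sym^2\Gamma'$, write $M^+$ for the colimit of its derived direct images on $\bQ$.

Consider the sheaves $\ker(\eps|A^{j+1})/\eps A^j$. They are supported on the diagonal. Their colimit on the Riemann--Zariski space $\varprojlim\Gamma'$ has zero stalks, by Lemma \ref{lem:exact} for valuation rings. Cohomology commutes with such limits of Noetherian spaces. So the two complexes of $\bN^+$ are quasi-isomorphic to $\cN_1^+$ and $\cN_2^+$. In particular their cohomology is bounded.

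By the K\"unneth formula, $(A^0)^+$ is the direct image of $\cR_\Gamma\boxtimes\cR_\Gamma$ under a finite map. Likewise $\cO_\Delta^+$ is the direct image of $\cR_\Gamma$. The complex $(\cO_\Delta^2)^+$ is again $\cR_\Gamma$, with a function on $\bQ$ acting through the square root of its restriction to the diagonal. All three therefore have coherent cohomology. Apply Lemma \ref{lem:period} in the category of quasi-coherent sheaves modulo coherent ones. It shows that $\cN_1^+$ and $\cN_2^+$ have coherent cohomology. Thus $\bN^+$ is a datum.

\textbf{(2)} \emph{Equivalences.} Let $B_W$ and $Y_W$ be the spaces of \S\ref{ss:inv} for $W$. For $i=1,2$ there are maps of data
\begin{align}
\bN(B/\bP)\longleftarrow{}&\bN(X^2/\bP)\longrightarrow\pr_{i*}\bN^+,\label{eq:global}\\
\bN(B_W/\bQ_i)\longleftar{}{}&\bN(W^2/\bQ_i)\longrightarrow\bN^+|_{\bQ_i}.\label{eq:local}
\end{align}
The left arrows are equivalences by Eq.\ \ref{eq:blowup}. For the right arrows, Theorem \ref{thm:vanish} and the K\"unneth formula show that the analogous maps for $A^0$, $\cO_\Delta$ and $\cO_\Delta^2$ are quasi-isomorphisms. Lemma \ref{lem:period}, applied to the cones, shows that the right arrows are equivalences too. The direct image of Eq.\ \ref{eq:local} under $\pr_i$ is the restriction of Eq.\ \ref{eq:global} to $\bP_i$.

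\textbf{(3)} \emph{A primitive of $\bN^+$.} We define $b^+$ at each $y\in\bQ(k)$.
\begin{itemize}
\item If $y\notin\Sym^2\Gamma$, the datum is zero near $y$. Take $0$.
\item If $y\in\Sym^2W$, push $b(<)$ forward from $Y_W$ and transport it along Eq.\ \ref{eq:local}. The result is the same for $i=1$ and $i=2$, because the two constructions coincide on $\bQ_1\cap\bQ_2$.
\item Otherwise $y$ is an inert point of $\Sym^2\Gamma$, since $\Gamma(k)\subseteq W$. Take $b(u)$, for any splitting $u$ on $\Gamma^2$ which is regular above $y$. By Corollary \ref{cor:inert}, the choice does not matter.
\end{itemize}

\textbf{(4)} \emph{Comparison.} Let $b_i$ be the primitive of $\pr_{i*}\bN^+$ obtained by pushing $b(<_i)$ forward from $Y$ to $\bP$ and transporting it along Eq.\ \ref{eq:global}. We claim that $b_i=\pr_{i*}b^+$. This can be checked at each $y\in\bP(k)$.

If $y\in\bP_i$, it follows from the definition of $b^+$ and the last sentence of (2).

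If $y\notin\bP_i$, then $y$ is an inert point of $\Sym^2X$ outside $\Sym^2W_i$. Choose a neighbourhood of $y$ in $\bP$ which has no other rational point, and over which $X^2$ carries a regular splitting $u$. Over this neighbourhood $b(<_i)=b(u)$. All rational points of $\Sym^2\Gamma$ above $y$ are of the third kind in (3). So over this neighbourhood also $b^+=b(u)$, with $u$ pulled back along $\pi_i\times\pi_i$. The maps in Eq.\ \ref{eq:global} commute with $s=u\sigma$. By Lemma \ref{lem:transport} they carry $b(u)$ to $b(u)$. This proves the claim.

\textbf{(5)} Push everything forward to $\Spec k$. All the data become acyclic, so transport becomes the identity of $k$. The direct image of $b_i$ is thus $\lambda(<_i)$. By (4), this equals the direct image of $b^+$, which does not depend on $i$.
\end{proof}

\begin{corollary}\label{cor:five}
Every birational permutation of an acyclic variety of dimension $n\leq5$ is even.
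\end{corollary}

\begin{proof}
By \cite[Thm.\ 1.1]{CP}, a reduced, separated, quasi-excellent Noetherian scheme of dimension at most three receives a proper birational morphism from a regular scheme. Apply this to $\Spec\cO_{\Gamma,\gamma}$, for a point $\gamma$ of codimension at most three. The morphism spreads out to a modification of a neighbourhood of $\gamma$. After shrinking the neighbourhood its source is regular, and hence smooth. The complement of the union of these neighbourhoods has dimension at most $n-4\leq1$. So Theorems \ref{thm:finite} and \ref{thm:main} apply.
\end{proof}

\section{The limits of the method}

The hypotheses on $q$ and on $X$ cannot be dropped.

\begin{example}[The field]
For $q=2$, the map $x\mapsto x+1$ is a transposition of $\bP^1(k)$. In our construction $q\geq4$ is needed to define $\beta$, and again for the points of $D$ in Proposition \ref{prop:local}.
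\end{example}

\begin{example}[The cohomology]
Let $\omega$ generate $\mathbf F_4^\times$. The elliptic curve $y^2+y=\omega x^3$ has three points over $\mathbf F_4$, and $y\mapsto y+1$ transposes two of them.
\end{example}

The bound on the dimension enters only through Theorem \ref{thm:finite}. In dimension six the set $\Sigma$ might contain a surface $C_1\times C_2$. Each projection contracts it to a curve, so Lemma \ref{lem:deligne} says nothing about it. By Theorem \ref{thm:main}, the parity question in all dimensions would be settled by the coherence of $\cR_\Gamma$ alone. Resolution of singularities implies this coherence, but it would be interesting to have a direct proof.

\end{document}
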